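\documentclass{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbf E}
\newcommand{\Prob}{\mathbf P}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[1]{\langle#1\rangle}
\newcommand{\id}{\mathrm{id}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Real}{Re}

\begin{document}
\title[Two generic flows suffice]{Two Generic Flows Suffice for Exponential Mixing and Enhanced Dissipation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Take two smooth incompressible flows on a closed manifold of dimension at least two, and toss a coin at each integer time to decide which one to run. We show that for an open and dense set of pairs, passive scalars mix exponentially fast, uniformly in the diffusivity $\kappa$, and dissipate on the optimal time scale $|\ln\kappa|$. The noise needs no density, and no Lyapunov function or expansion condition is assumed. The result comes from a spectral gap for the two point motion, which we prove for a $C^1$ open and $C^\infty$ dense set of pairs of volume preserving diffeomorphisms. In particular generic pairs are stably ergodic and stably exponentially mixing. This proves the smooth case of conjectures of Dolgopyat--Krikorian and DeWitt--Dolgopyat.
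\end{abstract}
\maketitle

\section{Introduction}

\subsection{Main Results}
Let $M$ be a closed, connected Riemannian manifold of dimension $d\ge2$ and unit volume, for instance the torus. We consider mean zero solutions of
\begin{equation}\label{e:ad}
\partial_t\rho+u\cdot\nabla\rho-\kappa\Delta\rho=0
\end{equation}
when the velocity is drawn afresh at every integer time. Let $\mathscr V$ be the space of smooth divergence free vector fields $v(x,t)$, $t\in[0,1]$, with the $C^\infty$ topology. Given i.i.d.\ elements $v_0,v_1,\dots$ of $\mathscr V$, set
\[
u(x,t)=v_n(x,t-n)\qquad\text{for }t\in[n,n+1).
\]
Our main result says that optimal mixing is the generic behavior, even if $v_n$ takes only two values.

\begin{theorem}\label{t:main}
There is an open and dense set $\mathscr G\subset\mathscr V\times\mathscr V$ with the following property. Suppose the support of the law of $v_0$ is bounded in $C^1$ and contains both members of some pair in $\mathscr G$. Then for all $s,\alpha>0$ and $q<\infty$ there are $\gamma>0$ and a random variable $\mathcal D$ with $\E\mathcal D^q<\infty$ such that, almost surely, every mean zero solution of \eqref{e:ad} satisfies
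\begin{align}
\norm{\rho_t}_{H^{-s}}&\le\mathcal De^{-\gamma t}\norm{\rho_0}_{H^s}&&\text{for all }\kappa\ge0,\ t\ge0,\label{e:mix}\\
\norm{\rho_t}_{L^\infty}&\le\frac{\mathcal D}{\kappa^{\frac d2+\alpha}}e^{-\gamma t}\norm{\rho_0}_{L^1}&&\text{for all }\kappa\in(0,1],\ t\ge1.\label{e:ed}
\end{align}
Neither $\gamma$ nor $\mathcal D$ depends on $\kappa$.
\end{theorem}

\begin{remark}
Estimate \eqref{e:ed} is the one obtained by Cooperman, Iyer and Son \cite{CIS} under Harris conditions, here with a single random constant for all $\kappa$. It bounds the uniform mixing time of the associated diffusion by $O(|\ln\kappa|)$, and this order cannot be improved for Lipschitz flows \cite{BBP21,Seis}. Two flows cannot be replaced by one: by KAM theory, a nonempty open set of time periodic flows in two dimensions has invariant curves that block mixing.
\end{remark}

Theorem \ref{t:main} follows from a statement about maps. For a volume preserving diffeomorphism $f$, let $T_f\psi=\psi\circ f^{-1}$ and $U_f=T_{f\times f}$. Let $L^2_0$ denote the mean zero functions on $M$, and put $\mathcal H=L^2_0\otimes L^2_0\subset L^2(M^2)$. We say that $(f,g)$ has \emph{two point gap} $c>0$ if
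\begin{equation}\label{e:gap}
\norm{U_f\Psi-z\Psi}+\norm{U_g\Psi-z\Psi}\ge c\norm\Psi\qquad\text{for all }\Psi\in\mathcal H,\ z\in\mathbb C,\ |z|=1.
\end{equation}

\begin{theorem}\label{t:gap}
There is a $C^1$ open set $\mathscr O$ of pairs of volume preserving $C^1$ diffeomorphisms of $M$ such that:
\begin{enumerate}
\item every pair in $\mathscr O$ has a two point gap, with a locally uniform constant;
\item every smooth volume preserving pair is a $C^\infty$ limit of smooth pairs in $\mathscr O$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{c:erg}
If $(f,g)\in\mathscr O$, then every set invariant under both maps has volume $0$ or $1$. Moreover, let $w_n$ be the composition of $n$ maps chosen independently from $\{f,g\}$ with fixed positive probabilities. Then for each $s>0$, the norm $\norm{T_{w_n}}_{H^s_0\to H^{-s}}$ decays exponentially, almost surely.
\end{corollary}

\begin{remark}
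Smooth volume preserving diffeomorphisms are $C^1$ dense among the $C^1$ ones \cite{Avila}, so $\mathscr O$ is open and dense in the $C^1$ category as well. Our argument is perturbative. It does not decide whether a prescribed pair belongs to $\mathscr O$, and it does not treat genericity within the smaller class of steady velocity fields.
\end{remark}

\subsection{Motivation and Literature Review}
Random stirring is expected to mix at an exponential rate unless some special structure prevents it. The rigorous theory rests on the observation of Dolgopyat, Kaloshin and Koralov \cite{DKK} that it is enough to control the motion of two particles. This was carried out for stochastic fluid models by Bedrossian, Blumenthal and Punshon-Smith \cite{BBP21,BBP22}, and for random maps, including Pierrehumbert's shears, by Blumenthal, Coti Zelati and Gvalani \cite{BCG}. The Harris theorem of \cite{CIS} made the latter uniform in $\kappa$. More recent examples and refinements appear in \cite{ACF,BC,BFP,Melzi}. In these works the randomness that drives the mixing has a density, which is used to produce small sets, or a mixing property is assumed at $\kappa=0$. Deterministic exponential mixers, such as the Lipschitz flow of \cite{ELM} or the smooth steady flow of \cite{JZ}, are special constructions. This leaves a basic problem.

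\begin{question}\label{q:main}
Does a typical random flow mix exponentially when the noise takes finitely many values, or only two?
\end{question}

In smooth dynamics, Question \ref{q:main} goes back to Dolgopyat and Krikorian \cite{DK}, who treated perturbations of rotations of even dimensional spheres and conjectured that stable ergodicity is generic. DeWitt and Dolgopyat \cite{DD24,DD25} conjectured that generic pairs are exponentially mixing. They proved exponential mixing for systems that \emph{expand on average} on surfaces, and for weakly mixing systems that coexpand on average in any dimension. These hypotheses have been verified in examples \cite{Chung}, and after enlarging the system by additional maps \cite{Elliott,Potrie}. For generic pairs of area preserving surface diffeomorphisms, Koropecki and Nassiri \cite{KN} proved topological transitivity. To our knowledge, neither conjecture was known on any manifold.

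We do not prove that expansion on average is generic. We use a weaker property: that $f$ and $g$ preserve no common probability measure on the bundle of cotangent directions. It forces almost invariant functions to have low frequency. This implication is in the spirit of the microlocal arguments in \cite{BFP,DD25}, and of spectral gap criteria for algebraic actions \cite{FS}. The main work is to show that the property is dense, and here we use a dichotomy.

An invariant measure makes its covectors grow subexponentially along a symmetric random walk. If the derivative itself grows, this confines the covector to many hyperplanes at once, which a random perturbation rules out. If the derivative does not grow, the pigeonhole principle yields words that are almost the identity on a small ball. A second, much smaller, perturbation makes these words imitate all affine volume preserving motions of the ball, and no measure on directions is invariant under all of those.

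Extracting vector fields from elements close to the identity is an idea of Nakai and Rebelo \cite{Nakai,Rebelo}; see also Ghys \cite{Ghys}. Perturbing independently at isolated points of an orbit is a technique familiar from Kaloshin--Hunt \cite{KH} and Tsujii \cite{Tsujii}. The growth estimate for covectors is the forward--backward martingale argument of Lyons and Zheng \cite{LZ}, in the discrete form used in \cite{NPSS}.

\subsection*{Plan of this paper}
Section \ref{s:prelim} collects notation and quoted results. Section \ref{s:proof} states four lemmas and derives the theorems from them. The first lemma is the heart of the paper. Section \ref{s:walk} constructs a random walk whose paths contain isolated points, and Section \ref{s:scatter} uses it to prove that lemma. The other three lemmas are proved in Sections \ref{s:compact}--\ref{s:diff}.

\section{Notation and Preliminaries}\label{s:prelim}

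All diffeomorphisms preserve volume, and are smooth unless stated otherwise. Unlabelled norms of functions are $L^2$ norms. A diffeomorphism $F$ acts on the unit cotangent bundle $S^*M$ by
\[
\hat F(x,\xi)=\Bigl(F(x),\frac{L\xi}{|L\xi|}\Bigr),\qquad L=DF(x)^{-\mathsf T}.
\]
We call $(f,g)$ \emph{scattering} if $\hat f$ and $\hat g$ have no common invariant Borel probability measure. By weak compactness, this is an open condition.

We quote the following facts. By Robinson \cite{Rob}, a $C^\infty$ dense set of volume preserving diffeomorphisms has only nondegenerate periodic points, and hence finitely many of each period. By Moser \cite{Moser}, $M$ has a finite atlas of volume preserving charts; all charts below are translates of these. Moser's argument also joins any volume preserving diffeomorphism near the identity to the identity by a small volume preserving isotopy. Thus the map sending $v\in\mathscr V$ to its time one flow is continuous and open.

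Let $S^\kappa_{s,t}$ be the solution operator of \eqref{e:ad} on mean zero functions. It is a contraction on each $L^p$. If $u$ is bounded in $C^1$, energy estimates give
\begin{equation}\label{e:energy}
2\kappa\int_s^t\norm{\nabla\rho_\tau}^2d\tau=\norm{\rho_s}^2-\norm{\rho_t}^2,\qquad\norm{\nabla\rho_t}\le e^{C(t-s)}\norm{\nabla\rho_s}.
\end{equation}
These estimates and Nash's inequality imply, for $0<\kappa\le1$,
\begin{equation}\label{e:smooth}
\norm{S^\kappa_{t,t+1}}_{L^2\to H^1}\le C\kappa^{-1/2},\qquad\norm{S^\kappa_{t,t+1/2}}_{L^1\to L^2}\le C\kappa^{-d/4}.
\end{equation}
The adjoint operators satisfy the same bounds.

\section{Proof of Theorems \ref{t:main} and \ref{t:gap}}\label{s:proof}

The main step is the density of scattering pairs. Only one of the two maps has to be perturbed.

\begin{lemma}\label{l:scatter}
If $f$ has finitely many periodic points of each period, then $(f,g)$ is scattering for a $C^\infty$ dense set of $g$.
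\end{lemma}

For a scattering pair, almost invariant functions cannot escape to high frequency.

\begin{lemma}\label{l:compact}
If $(f,g)$ is scattering, there is a constant $C$ such that
\begin{equation}\label{e:compact}
\norm\Psi\le C\bigl(\norm{U_{f'}\Psi-z\Psi}+\norm{U_{g'}\Psi-z\Psi}+\norm\Psi_{H^{-1/2}}\bigr)
\end{equation}
for all $\Psi\in L^2(M^2)$, all $|z|=1$, and all $C^1$ pairs $(f',g')$ in a $C^1$ neighborhood of $(f,g)$.
\end{lemma}

The remaining low frequency obstruction disappears after a further perturbation.

\begin{lemma}\label{l:erg}
Let $f$ be as in Lemma \ref{l:scatter}. For a $C^\infty$ dense set of $g$, the pair $(f,g)$ is scattering, and only the constants in $L^2(M^2)$ are invariant under both $U_f$ and $U_g$.
\end{lemma}

Finally, diffusion can alter the two point motion only by dissipating energy.

\begin{lemma}\label{l:diff}
Let $v\in\mathscr V$ have time one flow $f$, and let $\mathbb S=S^\kappa_{0,1}\otimes S^\kappa_{0,1}$ for the velocity $v$. Then for all $\kappa\ge0$ and $\Psi\in\mathcal H$,
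\[
\norm{\mathbb S\Psi-U_f\Psi}^2\le C\bigl(\norm\Psi^2-\norm{\mathbb S\Psi}^2\bigr),
\]
where $C$ depends only on $M$ and a bound for $\norm v_{C^1}$.
\end{lemma}

We first show how these lemmas give the main results.

\begin{proof}[Proof of Theorem \ref{t:gap}]
The pairs $(f,g)$ produced by Lemma \ref{l:erg} are $C^\infty$ dense. It is enough to show that each has a $C^1$ neighborhood on which \eqref{e:gap} holds with a fixed $c$, since we can then let $\mathscr O$ be the union of these neighborhoods.

If not, there are $(f_j,g_j)\to(f,g)$ in $C^1$, $z_j\to z$ and unit vectors $\Psi_j\in\mathcal H$ for which the left side of \eqref{e:gap} tends to $0$. Pass to a subsequence with $\Psi_j\rightharpoonup\Psi$. By \eqref{e:compact} and the compactness of $L^2\subset H^{-1/2}$, we have $\Psi\ne0$. The unitaries $U_{f_j}^{\pm1},U_{g_j}^{\pm1}$ converge strongly, so $U_f\Psi=U_g\Psi=z\Psi$.

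Regard $\Psi$ as the kernel of a Hilbert--Schmidt operator on $L^2_0$. Then $T_f\Psi T_f^*=T_g\Psi T_g^*=z\Psi$, so $\Psi\Psi^*$ commutes with $T_f$ and $T_g$. Its kernel is a nonzero invariant element of $\mathcal H$. This contradicts Lemma \ref{l:erg}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\mathscr G$ consist of the pairs whose time one flows form a pair in $\mathscr O$. It is open and dense, since the time one map is continuous and open.

Let $\mathbb S$ and $U$ be the random operators of Lemma \ref{l:diff} associated with $v_0$, and let $P_\kappa=\E\,\mathbb S$. The two members of the given pair in $\mathscr G$ have neighborhoods of positive probability on which \eqref{e:gap} holds uniformly. Hence $\E\norm{U\Psi-z\Psi}^2\ge c$ for all unit $\Psi\in\mathcal H$ and $|z|=1$. By Lemma \ref{l:diff},
\[
2-2\Real\ip{P_\kappa\Psi,z\Psi}=\E\bigl[\norm{\mathbb S\Psi-z\Psi}^2+1-\norm{\mathbb S\Psi}^2\bigr]\ge c\,\E\norm{U\Psi-z\Psi}^2 .
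\]
So the numerical radius of $P_\kappa$ is at most $1-c_1$, with $c_1\in(0,1)$ independent of $\kappa$. Its resolvent has norm at most $2/c_1$ on the circle of radius $1-c_1/2$, and Cauchy's formula gives
\begin{equation}\label{e:power}
\norm{P_\kappa^n}\le Ce^{-cn}\qquad\text{for all }\kappa\ge0.
\end{equation}

Let $e_j$ be a real orthonormal basis of $L^2_0$ with $-\Delta e_j=\lambda_je_j$. By Weyl's law, $K=\sum_j\lambda_j^{-d}e_j\otimes e_j$ belongs to $\mathcal H$. Writing $y_n(\kappa)=\norm{S^\kappa_{0,n}}_{H^d\to H^{-d}}$, independence gives
\begin{equation}\label{e:HS}
\E\,y_n(\kappa)^2\le C\,\E\sum_{j,k}\lambda_j^{-d}\lambda_k^{-d}\ip{S^\kappa_{0,n}e_j,e_k}^2=C\ip{P_\kappa^nK,K}\le Ce^{-c_2n}.
\end{equation}

Next we take the supremum over $\kappa$. Pair a solution with diffusivity $\kappa$ against an adjoint solution with diffusivity $\kappa'$. By \eqref{e:energy},
\[
\norm{S^\kappa_{0,n}-S^{\kappa'}_{0,n}}_{L^2\to L^2}\le\frac{|\kappa-\kappa'|}{2\sqrt{\kappa\kappa'}},\qquad\norm{S^\kappa_{0,n}-S^0_{0,n}}_{H^1\to H^{-1}}\le\kappa e^{Cn}.
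\]
Thus $Cne^{c_2n/4}$ values of $\kappa$ determine $y_n$ on $[0,1]$ up to an error $Ce^{-c_2n/4}$. For $\kappa\ge1$, the Poincar\'e inequality gives $y_n\le Ce^{-cn}$. Therefore $Y_n=\sup_{\kappa\ge0}y_n(\kappa)$ satisfies $\E Y_n\le Ce^{-cn}$, and also $Y_n\le C$.

We may assume $s\le1$ and $\alpha\le1$. Interpolation and \eqref{e:energy} give $\norm{S^\kappa_{0,t}}_{H^s\to H^{-s}}\le CY_{\lfloor t\rfloor}^{s/d}$. So \eqref{e:mix} holds with $\mathcal D=C\sup_ne^{\gamma n}Y_n^{s/d}$, which has a finite $q$-th moment if $\gamma$ is small.

Now apply \eqref{e:mix} with $s=1$ to a time shift of the sequence $(v_n)$, and call the resulting constants $\mathcal D',\gamma'$. By \eqref{e:smooth}, for $t\ge5$,
\[
\norm{S^\kappa_{1,\lfloor t\rfloor-1}}_{L^2\to L^2}\le\min\{1,C\kappa^{-1}\mathcal D'e^{-\gamma't}\}\le(C\kappa^{-1}\mathcal D'e^{-\gamma't})^\alpha .
\]
Using the Nash bound at both ends of the time interval gives \eqref{e:ed}, after adjusting $\mathcal D$ and $\gamma$. For $1\le t\le5$ the Nash bound alone suffices.
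\end{proof}

\begin{proof}[Proof of Corollary \ref{c:erg}]
If $\psi\in L^2_0$ is invariant, so is $\psi\otimes\psi$, and \eqref{e:gap} forces $\psi=0$. The proofs of \eqref{e:power} and \eqref{e:HS} apply with $U$ in place of $\mathbb S$. The Borel--Cantelli lemma and interpolation finish the proof.
\end{proof}

\section{A random walk with isolated sites}\label{s:walk}

In this section and the next we fix $f$ as in Lemma \ref{l:scatter}, a diffeomorphism $g_0$, an integer $r\ge6$ and a small $\eta>0$. Our goal is a scattering pair $(f,g)$ with $\norm{g-g_0}_{C^r}\le4\eta$. All maps called $g$ are tacitly within distance $1$ of $g_0$ in $C^r$. Constants $C$ may depend on $M,f,g_0,r$, but not on the scale index $k$ introduced below.

\subsection{Words and sites}
Let $b_1$ be a large absolute integer, and set
\[
b_0=2,\qquad b_{k+1}=b_k^2,\qquad p_k=\exp(-b_k^{1/3})\quad(k\ge1),\qquad J=b_1^{21}.
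\]
A \emph{letter} is a triple $(a,a',\sigma)\in\{-J,\dots,J\}^2\times\{\pm1\}$, and it acts by $f^{a'}g^\sigma f^a$. The set of letters is closed under inversion. A \emph{word} $w$ is a sequence of letters. We write $w_t$ for the composition of its first $t$ letters, and $x_t=w_t(x)$. The $t$-th \emph{site} of $w$, started from $x$, is
\[
z_t=\begin{cases}f^{a_t}(x_{t-1})&\text{if }\sigma_t=1,\\ g^{-1}f^{a_t}(x_{t-1})&\text{if }\sigma_t=-1.\end{cases}
\]
The behavior of $w$ near $x$ depends on $g$ only through its germs at the sites. We use $\Prob_x$ for independent, uniformly distributed letters, and $\mathcal F_t$ for the $\sigma$-algebra generated by the first $t$ of them.

Given radii $\ell_0\ge\ell_1\ge\cdots$, consider the following properties of $g$.
\begin{itemize}
\item[$(D_0)$] $\Prob_x(\dist(z_2,Y)\le\ell_0)\le1/200$ for every $x$ and every set $Y$ of at most $b_1^{20}$ points. The set $Y$ may depend on the first letter.
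\item[$(D_k)$] $\Prob_x(\dist(z_{b_k},y)\le\ell_k)\le p_k$ for all $x,y\in M$. (Here $k\ge1$.)
\end{itemize}

\begin{lemma}\label{l:iso}
Suppose $(D_0),\dots,(D_k)$ hold. Let $Y\subset M$ be finite, $n\ge10b_k$, and $n+\#Y\le\max\{b_1,b_k\}^{20}$. Then, outside an event of $\Prob_x$-probability at most $b_k\exp(-n/(200b_k))$, at least $3n/5$ of the sites $z_1,\dots,z_n$ are at distance more than $\ell_k/2$ from $Y$ and from all the other sites.
\end{lemma}

\begin{proof}
Call step $t$ \emph{stale} if $z_t$ is within $\ell_k$ of $Y\cup\{z_s:s<t\}$. We claim that for $t>b_k$ this has probability at most $1/100$, conditionally on $\mathcal F_{t-b_k}$. For $k=0$ this follows from $(D_0)$. For $k\ge1$, use the Markov property with $(D_0)$ for $t-s<b_1$, with $(D_i)$ for $b_i\le t-s<b_{i+1}$, $1\le i<k$, and with $(D_k)$ for the remaining sites and for $Y$. The total is at most $1/200+\sum_{i\ge1}b_i^{20}p_i\le1/100$.

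Each residue class of steps $t>b_k$ modulo $b_k$ has at least $n/(2b_k)$ elements. By the Azuma--Hoeffding inequality, more than a tenth of them are stale with probability at most $\exp(-n/(200b_k))$. Outside these $b_k$ events, at most $b_k+n/10\le n/5$ steps are stale.

The sites of the other steps are more than $\ell_k$ apart from each other and from $Y$. Each stale site is within $\ell_k/2$ of at most one of them, which leaves at least $3n/5$.
\end{proof}

\subsection{Random perturbations}\label{s:noise}
Let $\ell$ be small and $0<\epsilon\le\ell^{r+3}$. Choose a maximal $\ell/100$-separated set of \emph{centers} $c\in M$, each with a volume preserving chart centered at $c$. Let $\omega_c=(\tau,A)$ be independent and uniform in the unit ball of $\R^d\times\mathfrak{sl}_d$, a space whose dimension we denote by $m$.

Let $X_c$ be a divergence free field, linear in $\omega_c$ and supported in $B(c,\ell/20)$, which equals $\tau+Ay$ on $B(c,\ell/50)$. It is obtained by cutting off the radial primitive of the closed form $\iota_{\tau+Ay}\,dy$. Let $h$ be the time one map of $\epsilon\sum_cX_c$. The supports have bounded overlap, so
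\begin{equation}\label{e:h}
\norm{h-\id}_{C^j}\le C\epsilon\ell^{-j}\qquad(0\le j\le r).
\end{equation}
We will replace $g$ by $gh$, and write $\Prob_\omega$ for the law of the coefficients.

Suppose $\dist(z,c)\le\ell/80$, and freeze all coefficients except $\omega_c$. The derivative of $\omega_c\mapsto(h^{\pm1}(z),Dh^{\pm1}(z))$ differs by $O(\epsilon^2\ell^{-2})$ from $\pm\epsilon$ times the linear isomorphism $(\tau,A)\mapsto(\tau+Az,A)$. Hence:
\begin{equation}\label{e:jet}
\begin{gathered}
\text{the law of }(h^{\pm1}(z),Dh^{\pm1}(z))\text{ is supported in a ball of radius }C\epsilon,\\
\text{and has density at most }C\epsilon^{-m}\text{ on }\R^d\times SL_d(\R).
\end{gathered}
\end{equation}
The density is with respect to the product of Lebesgue and Haar measure. In particular $h^{\pm1}(z)$ has density at most $C\epsilon^{-d}$.

We will use \eqref{e:jet} three times, always in the following way. Fix a starting point $x$ and words $w^1,\dots,w^q$, with a \emph{marked} step $t_i$ in $w^i$. Call this family \emph{separated} if, for every $i$, the marked site of $w^i$ is more than $\ell/3$ away from all other sites of $w^1,\dots,w^i$. Let $c_i$ be a center nearest to that marked site, computed with $g$. Assume that, for all values of the coefficients, replacing $g$ by $gh$ moves each marked site by at most $\ell/1000$.

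Let $h_i$ be the map $h$ with $\omega_{c_{i+1}},\dots,\omega_{c_q}$ set to zero. Suppose the family is separated for $gh$. Then the $c_i$ are distinct, and among all steps of $w^1,\dots,w^i$ only the marked step of $w^i$ feels $\omega_{c_i}$. So, near $x$,
\begin{equation}\label{e:factor}
w^i=\Phi_i^+\circ h_i^{\pm1}\circ\Phi_i^-,
\end{equation}
where $\Phi_i^\mp$ are the parts of the word before and after the marked application of $h^{\pm1}$, computed with $gh_{i-1}$. The same holds for every initial segment of $w^i$ that contains the marked step.

The maps $\Phi_i^\pm$ are volume preserving and do not depend on $\omega_{c_i},\dots,\omega_{c_q}$, and \eqref{e:jet} applies to $h_i$ at the point $\Phi_i^-(x)$. Integrating successively over $\omega_{c_q},\dots,\omega_{c_1}$, we see that \emph{on the event that the family is separated, the probability bounds obtained from \eqref{e:jet} and \eqref{e:factor} for the individual words multiply}.

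\subsection{Non-concentration at small scales}

\begin{lemma}\label{l:diffuse}
There are maps $g_k$ within $2\eta$ of $g_0$ in $C^r$, and radii $\ell_k\to0$, such that every $g$ with $\norm{g-g_k}_{C^0}\le\ell_k^2$ satisfies $(D_0),\dots,(D_k)$. Moreover $\ell_k\ge\exp(-b_k^2)$ for all large $k$.
\end{lemma}

\begin{proof}
Let $P$ be the finite set of periodic points of $f$ with period at most $2J$. Each $f^j$ has finitely many fixed points. So, after moving $g_0$ by less than $\eta$, we may assume that
\[
f^j(g_0^\sigma P)\cap g_0^\sigma P=\emptyset\qquad\text{for }1\le j\le2J,\ \sigma=\pm1.
\]
The perturbed map will be the first term of our sequence, and we keep the name $g_0$ for it in this proof.

For any $x$ and $\sigma$, at most one $a\in\{-J,\dots,J\}$ has $g_0^\sigma f^a(x)\in P$. Since $P$ is $f$-invariant, $\Prob_x(x_1\in P)\le1/(2J+1)$. By compactness the same bound holds for an open set $P'\supset P$, uniformly in $x$ and in $g$ near $g_0$.

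If $x_1\notin P'$, the points $f^a(x_1)$ are uniformly separated, and so are their images under $g^{-1}$. For small $\ell_0$, a ball of radius $\ell_0$ therefore contains $z_2$ with conditional probability at most $1/(2J+1)$. As $(b_1^{20}+1)/(2J+1)\le1/200$, property $(D_0)$ holds whenever $\norm{g-g_0}_{C^0}\le\ell_0^2$, provided $\ell_0$ is small.

Suppose $g_k$ and $\ell_k$ are given. Put
\[
n=b_{k+1},\qquad\ell=\ell_k,\qquad\epsilon=\ell^{r+3}e^{-C_1n},\qquad\ell_{k+1}=\epsilon^2,
\]
where $C_1$ is a large constant. For all coefficients, $g_kh$ satisfies $(D_0),\dots,(D_k)$, and the first $n$ sites of a word are within $C^n\epsilon\le\ell/1000$ of their unperturbed positions.

Fix $x,y$, and suppose that for $g_kh$ we have
\begin{equation}\label{e:conc}
\Prob_x(\dist(z_n,y)\le3\ell_{k+1})>p_{k+1}.
\end{equation}
Note that $p_{k+1}>b_k\exp(-n/(200b_k))$. Apply Lemma \ref{l:iso} repeatedly, with $Y$ the set of sites of the words already chosen. We obtain a separated family of eleven words of length $n$, with marks $t_i<n$, whose last sites all lie within $3\ell_{k+1}$ of $y$.

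As in \eqref{e:factor}, the last site of $w^i$ is the image of $h_i^{\pm1}(\Phi_i^-(x))$ under a volume preserving map that does not depend on $\omega_{c_i}$. So a given marked family has these properties with $\Prob_\omega$-probability at most $(C\ell_{k+1}^d\epsilon^{-d})^{11}=(C\epsilon^d)^{11}$. There are at most $C^n$ marked words. If $C_1$ is large, \eqref{e:conc} therefore has probability at most $\epsilon^{11d/2}$.

Let $x$ range over an $\epsilon^3$-net and $y$ over an $\epsilon^2$-net. This gives at most $C\epsilon^{-5d}$ pairs, so for some $h$ the inequality \eqref{e:conc} fails for all of them. Set $g_{k+1}=g_kh$. Moving $x$ by $\epsilon^3$ and $g$ by $\epsilon^4$ moves $z_n$ by at most $C^n\epsilon^3\le\ell_{k+1}$. Thus $(D_{k+1})$ holds whenever $\norm{g-g_{k+1}}_{C^0}\le\ell_{k+1}^2$. Such maps are also within $\ell_k^2$ of $g_k$, which completes the induction.

By \eqref{e:h}, the total $C^r$ size of these perturbations is at most $C\sum_k\ell_k^3$, which is less than $\eta$ if $\ell_0$ is small. Finally, $|\ln\ell_{k+1}|=2(r+3)|\ln\ell_k|+2C_1b_{k+1}$, which gives $|\ln\ell_k|\le b_k^2$ for large $k$.
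\end{proof}

\section{Density of scattering pairs (Lemma \ref{l:scatter})}\label{s:scatter}

Fix a large $k$, and write $b=b_k$ and $\ell=\ell_k\ge e^{-b^2}$. We perturb $g_k$ twice more. Both perturbations are much smaller than $\ell^2$, so Lemma \ref{l:iso} remains available at level $k$. For a word started at $x$, write $L_t=Dw_t(x)^{-\mathsf T}$. Volume preservation gives $\norm{L_t}\ge1$.

\subsection{Invariant measures cannot see expansion}
After the first perturbation, every covector grows almost as fast as the norm of the derivative.

\begin{lemma}\label{l:transverse}
There is $g_*$ with $\norm{g_*-g_k}_{C^r}\le e^{-b^3/2}$ such that, for all $g$ with $\norm{g-g_*}_{C^1}\le e^{-b^7}$ and all $(x,\xi)\in S^*M$,
\begin{equation}\label{e:transverse}
\Prob_x\bigl(|L_t\xi|\le e^{-b^4}\norm{L_t}\text{ for some }t\le b^6\bigr)\le b^{-2}.
\end{equation}
\end{lemma}

\begin{proof}
Consider $g_kh$ with $\epsilon=e^{-b^3}$, and fix $(x,\xi)$. Call a word of length $b^6$ \emph{bad} if $|L_t\xi|\le2e^{-b^4}\norm{L_t}$ for some $t$. Since $\norm{L_t^{\pm1}}\le C^t$, this requires $t>b^2$. We consider families of $q=b^4$ words with marks $t_i\le b^2$. Their marked sites move by at most $C^{b^2}\epsilon\le\ell/1000$, so Section \ref{s:noise} applies.

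\emph{A separated word is rarely bad.} By \eqref{e:factor}, $L_t=L^+B^{-\mathsf T}L^-$, where $B=Dh_i^{\pm1}(z)$ and $z=\Phi_i^-(x)$. Here $L^-$ does not depend on $\omega_{c_i}$, and $\norm{(L^-)^{\pm1}}\le C^{b^2}$. The matrix $L^+$ depends on $\omega_{c_i}$ only through $h_i^{\pm1}(z)$. Let $e$ be a top right singular vector of $L^+$, and let $\xi'=L^-\xi/|L^-\xi|$. If the word is bad at time $t$, then
\[
|\ip{e,B^{-\mathsf T}\xi'}|\le C^{b^2}e^{-b^4}.
\]
The map $B\mapsto B^{-\mathsf T}\xi'$ is a submersion from $SL_d(\R)$ to $\R^d$, since $d\ge2$. By \eqref{e:jet} and Fubini's theorem, the displayed inequality has probability at most $C^{b^2}e^{-b^4}/\epsilon$. Sum over $t$ and over the marks. For any $q$ fixed words, the $\Prob_\omega$-probability that all are bad and admit marks forming a separated family is then at most $e^{-qb^4/2}$.

\emph{Most words are separated.} Fix the coefficients and a set $Y$ of at most $b^{10}$ points. Apply Lemma \ref{l:iso} with $n=b^2$. Except with probability $be^{-b/200}$, some $z_t$ with $t\le b^2/2$ is more than $\ell/2$ away from $Y$ and from the other sites up to time $b^2$. By $(D_k)$, the probability that a site $z_s$ with $b^2<s\le b^6$ comes within $\ell$ of one of the first $b^2/2$ sites is at most $b^8p_k$. The sum of these two probabilities is less than $b^{-2}/2$.

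Suppose now that $\Prob_x(\text{bad})>b^{-2}$. Choosing $q$ independent words one after another, we find that with probability at least $(b^{-2}/2)^q$ they are all bad and admit marks forming a separated family. Comparing this with the previous bound, Markov's inequality gives
\[
\Prob_\omega\bigl(\Prob_x(\text{bad})>b^{-2}\bigr)\le(2b^2e^{-b^4/2})^q\le e^{-b^8/3}.
\]
An $e^{-b^7}$-net of $S^*M$ has at most $e^{Cb^7}$ points. So for some $h$ we have $\Prob_x(\text{bad})\le b^{-2}$ throughout the net, and we set $g_*=g_kh$. Changing $(x,\xi)$, or $g$ in $C^1$, by $e^{-b^7}$ changes $L_t$ and $L_t\xi$ by at most $C^{b^6}e^{-b^7}$ for $t\le b^6$. This proves \eqref{e:transverse}.
\end{proof}

Call a word of length $n$ \emph{$\Lambda$-tame at $x$} if $\norm{Dw_t(x)^{\pm1}}\le\Lambda$ for all $t\le n$.

\begin{lemma}\label{l:slow}
Let $\norm{g-g_*}_{C^1}\le e^{-b^7}$. Suppose $\hat\nu$ is a probability measure invariant under $\hat f$ and $\hat g$, and let $\nu$ be its projection to $M$. Then on a set of $x$ of $\nu$-measure at least $4/5$, at least half of the words of length $b^9$ are $\Lambda$-tame at $x$. Here $\Lambda=\exp(C_2b^7)$, with $C_2$ independent of $k$, $g$ and $\hat\nu$.
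\end{lemma}

\begin{proof}
Draw $\hat x_0=(x,\xi)$ from $\hat\nu$, and put $\hat x_t=\hat w_t(\hat x_0)$. By invariance, each $\hat x_t$ has law $\hat\nu$ and is independent of the letters. Let $\phi_t=\ln|L_t\xi|-\ln|L_{t-1}\xi|$, and let $\beta(\hat x)$ be the mean of $\phi_1$ given $\hat x_0=\hat x$. Both are bounded.

The variables $\Delta_t=\phi_t-\beta(\hat x_{t-1})$ are martingale differences. The inverse of a uniform letter is uniform, so the variables $\Delta_t^*=-\phi_t-\beta(\hat x_t)$ are martingale differences for the reversed filtration, generated by $\hat x_t$ and the letters after $t$. Since
\[
2\ln|L_t\xi|=\sum_{j\le t}(\Delta_j-\Delta_j^*)+\beta(\hat x_0)-\beta(\hat x_t),
\]
Doob's inequality gives $\E\max_{t\le n}\bigl|\ln|L_t\xi|\bigr|\le C\sqrt n$. Together with \eqref{e:transverse} and $\norm{L_t}\le C^t$, this yields
\[
\E\max_{t\le b^6}\ln\norm{L_t}\le b^4+Cb^3+Cb^6b^{-2}\le Cb^4.
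\]
Split a word of length $b^9$ into $b^3$ blocks. By stationarity, $\E\max_{t\le b^9}\ln\norm{L_t}\le Cb^7$. Since $\norm{Dw_t}\le\norm{L_t}^{d-1}$, Markov's inequality shows that the word is $\Lambda$-tame with probability at least $9/10$, if $C_2$ is large. A second application of Markov's inequality finishes the proof.
\end{proof}

\subsection{Words close to the identity}
Along tame words, nonlinear effects are only polynomial in $\Lambda$.

\begin{lemma}\label{l:tame}
There is an absolute constant $K$ such that the following holds for large $\Lambda\ge n$. Let a word of length $n$ be $\Lambda$-tame at $x$ for $g$, and let $\norm{g'-g}_{C^5}\le\delta\le\Lambda^{-K}$. Then the word is $2\Lambda$-tame for $g'$ at every point of $B(x,\Lambda^{-K})$. On this ball each $w_t$ has $C^5$ norm at most $\Lambda^K$, and changes by at most $\Lambda^K\delta$ in $C^4$ when $g$ is replaced by $g'$. The same bounds hold for $w_t^{-1}$ on $B(x_t,\Lambda^{-K})$.
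\end{lemma}

\begin{proof}
Near $x_t$ use the coordinates $y\mapsto\exp_{x_t}(\Lambda^{-5}Dw_t(x)y)$, $|y|\le3$. In these coordinates each letter fixes $0$, has derivative $I$ there, and has derivatives of orders $2$ to $5$ bounded by $C\Lambda^{-2}$. Replacing $g$ by $g'$ changes it by at most $C\Lambda^6\delta$ in $C^5$. A composition of at most $n\le\Lambda$ such maps, or of their inverses, is within $C/\Lambda$ of the identity in $C^5$ on $\{|y|\le2\}$. The two versions of the composition differ by at most $Cn\Lambda^6\delta$ in $C^4$. Undoing the change of coordinates gives the claims.
\end{proof}

\begin{proof}[Proof of Lemma \ref{l:scatter}]
Let $n=b^9$, $\varrho=\exp(-b^{15/2})$ and $\epsilon=\varrho^3$. We show that $g=g_*h$ works for some $h$ as in Section \ref{s:noise}. For every $h$ this map is within $e^{-b^7}$ of $g_*$ in $C^r$, and so within $4\eta$ of $g_0$.

Fixed powers of $\Lambda$ and $\ell^{-1}$ are $\varrho^{-o(1)}$ as $k\to\infty$. We write $X\lesssim Y$ for $X\le\varrho^{-o(1)}Y$, uniformly in all the choices below. Fix a maximal $\varrho$-separated subset of $M$. Let $\mathcal T$ consist of those of its points at which at least half of the words of length $n$ are $2\Lambda$-tame for $g_*$. The set $\mathcal T$ does not depend on $h$.

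\smallskip\noindent\emph{Step 1: Finding loops.}
Fix $x\in\mathcal T$. Sort the $2\Lambda$-tame words by their $4$-jets at $x$, in charts, to accuracy $\varrho^3$. By Lemma \ref{l:tame} there are at most $\varrho^{-C}$ classes. So some class has probability at least $\varrho^C/2$, which is much larger than the bound $be^{-b^8/200}$ in Lemma \ref{l:iso}.

Put $q=3(m+d)$. By that lemma we can choose, within this class, a family $w^0,w^1,\dots,w^q$ whose marked sites are separated for $g_*$ with margin $\ell/2$. By Lemma \ref{l:tame}, passing to $g_*h$ moves all sites by $\lesssim\epsilon$. So the family is separated for every $h$.

Define $\Theta_i=(w^0)^{-1}\circ w^i$ for $1\le i\le q$, computed with $g_*h$, and use a volume preserving chart centered at $x$. When $h=\id$, the $4$-jet of $\Theta_i-\id$ at $x$ is $\lesssim\varrho^3$, and its $C^5$ norm near $x$ is $\lesssim1$. Taylor's formula, \eqref{e:h} and Lemma \ref{l:tame} then give, for every $h$ and any fixed $C$,
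\begin{equation}\label{e:loop}
\norm{\Theta_i-\id}_{C^2(B(x,C\varrho))}\lesssim\epsilon.
\end{equation}
We may therefore write $\Theta_i(0)=\epsilon\tau_i$ and $D\Theta_i(0)=\exp(\epsilon A_i)$, where $\zeta_i=(\tau_i,A_i)\in\R^d\times\mathfrak{sl}_d$ and $|\zeta_i|\lesssim1$.

\smallskip\noindent\emph{Step 2: The loops point in all directions.}
By \eqref{e:factor}, $\Theta_i$ is obtained near $x$ by composing $h_i^{\pm1}$ on both sides with volume preserving maps that do not depend on $\omega_{c_i},\dots,\omega_{c_q}$. On $1$-jets this operation preserves the product of Lebesgue and Haar measure. So by \eqref{e:jet}, the conditional density of $\zeta_i$ is at most $C$. As $|\zeta_i|\lesssim1$, for each unit vector $\theta\in\R^m$ we obtain
\[
\Prob_\omega\bigl(|\ip{\theta,\zeta_i}|\le2\varrho^{1/2}\text{ for all }1\le i\le q\bigr)\lesssim\varrho^{q/2}.
\]
Take a union bound over $x\in\mathcal T$ and over a $\varrho$-net of vectors $\theta$. There are at most $C\varrho^{-d-m}$ terms, and $q/2>d+m$. So we can fix $h$ such that $\max_i|\ip{\theta,\zeta_i}|\ge\varrho^{1/2}$ for every $x\in\mathcal T$ and every unit $\theta$. By duality:
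\begin{equation}\label{e:span}
\text{every unit vector in }\R^m\text{ equals }\textstyle\sum_i\lambda_i\zeta_i\text{ with }\sum_i|\lambda_i|\le\varrho^{-1/2}.
\end{equation}

\smallskip\noindent\emph{Step 3: Invariant measures are almost affine invariant.}
Suppose $\hat\nu$ is a probability measure invariant under $\hat f$ and $\hat g$, with projection $\nu$. It is then invariant under every $\hat\Theta_i$. Fix $x\in\mathcal T$ and dilate the chart by $\varrho^{-1}$. This gives coordinates $(y,\xi)\in\R^d\times S^{d-1}$ on $S^*M$ near $x$. The field $\tau+Ay$ lifts to
\[
\mathcal L_{\tau,A}=(\tau+Ay)\cdot\nabla_y-(A^{\mathsf T}\xi)^\perp\cdot\nabla_\xi,
\]
where $\perp$ denotes projection orthogonal to $\xi$. By \eqref{e:loop}, in these coordinates
\[
\Theta_i(y)=y+\epsilon(\varrho^{-1}\tau_i+A_iy)+R_i(y),\qquad\norm{R_i}_{C^1}\lesssim\epsilon\varrho
\]
on bounded sets.

Let $\psi$ be a fixed smooth compactly supported function, and put $\mu_x=\nu(B(x,C\varrho))$. Expand $\int(\psi\circ\hat\Theta_i-\psi)\,d\hat\nu=0$ to first order. The quadratic terms are $\lesssim(\epsilon/\varrho)^2=\epsilon\varrho$. Dividing by $\epsilon$, we get
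\[
\Bigl|\int\mathcal L_{\tau_i/\varrho,A_i}\psi\,d\hat\nu\Bigr|\lesssim\varrho\,\mu_x.
\]
The operator $\mathcal L_{\tau,A}$ is linear in $(\tau,A)$. So \eqref{e:span} gives, for any fixed $\tau$ and $A$,
\begin{equation}\label{e:affine}
\Bigl|\int\mathcal L_{\tau,0}\psi\,d\hat\nu\Bigr|+\Bigl|\int\mathcal L_{0,A}\psi\,d\hat\nu\Bigr|\lesssim\varrho^{1/2}\mu_x.
\end{equation}

\smallskip\noindent\emph{Step 4: Contradiction.}
Let $\chi(y)\ge0$ be a fixed bump function that equals $1$ on a ball large enough to contain the image of $B(x,\varrho)$. For symmetric traceless $A$, put $Q_A(\xi)=\ip{A\xi,\xi}$. With $\mathbf e_j$ the standard basis of $\R^d$, a direct computation gives
\[
\sum_{j=1}^d\mathcal L_{\mathbf e_j,0}\bigl((Ay)_j\,\chi\,Q_A\bigr)-\mathcal L_{0,A}(\chi Q_A)=2\chi\,|(A\xi)^\perp|^2.
\]
Sum this over a basis of the symmetric traceless matrices. Since $d\ge2$, they have no common eigenvector, so the right side sums to at least $c\chi$. Integrating and using \eqref{e:affine},
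\[
\nu(B(x,\varrho))\lesssim\varrho^{1/2}\,\nu(B(x,C\varrho))\qquad\text{for all }x\in\mathcal T.
\]
The balls $B(x,C\varrho)$ have bounded overlap. Thus the closed $\varrho$-neighborhood of $\mathcal T$ has $\nu$-measure $\lesssim\varrho^{1/2}$.

On the other hand, suppose that half of the words are $\Lambda$-tame for $g$ at a point $x'$. By Lemma \ref{l:tame}, they are $2\Lambda$-tame for $g_*$ at the nearest point of the net, which therefore belongs to $\mathcal T$. By Lemma \ref{l:slow}, the closed $\varrho$-neighborhood of $\mathcal T$ has $\nu$-measure at least $4/5$. For large $k$ this is a contradiction. So $(f,g)$ is scattering, and since $r$ and $\eta$ were arbitrary, the lemma follows.
\end{proof}

\section{Compactness of almost invariant functions (Lemma \ref{l:compact})}\label{s:compact}

We use a positive commutator. The operators are built from resolvents, which makes the estimate stable under $C^1$ perturbations. The pseudodifferential calculus we need is in \cite[\S18.1]{Hor}.

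\begin{proof}[Proof of Lemma \ref{l:compact}]
Let $F_1=f\times f$ and $F_2=g\times g$. Their lifts have no common invariant probability measure on $S^*(M^2)$. Indeed, such a measure would charge one of the invariant sets $\{\xi\ne0\}$ and $\{\xi'\ne0\}$, where $(\xi,\xi')$ is the covector. Its restriction to that set would project to a nonzero invariant measure on $S^*M$. There is then no invariant probability measure on the projectivized cotangent bundle either, since it would lift symmetrically.

By the Hahn--Banach theorem, the space of coboundaries contains a strictly positive function. That is, there are continuous real functions $a_1,a_2$ on the projectivized cotangent bundle of $M^2$ with
\[
\sum_{i=1}^2(a_i\circ\hat F_i-a_i)>2.
\]
By the Stone--Weierstrass theorem, we may take each $a_i$ to be a polynomial in functions $\xi(X)\xi(Y)/|\xi|^2$, where $X,Y$ are smooth vector fields on $M^2$ and $\xi$ now denotes a covector on $M^2$. These functions are the principal symbols of the order zero operators $R_{X,Y}=X(1-\Delta)^{-1}Y^*$. Let $\mathcal A_i$ be the corresponding polynomial in the $R_{X,Y}$.

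The operator $T_{F_i}^*\mathcal A_iT_{F_i}$ has principal symbol $a_i\circ\hat F_i$. So G\aa rding's inequality gives
\begin{equation}\label{e:comm}
\Real\sum_i\ip{(T_{F_i}^*\mathcal A_iT_{F_i}-\mathcal A_i)\Psi,\Psi}\ge2\norm\Psi^2-C\norm\Psi_{H^{-1/2}}^2.
\end{equation}

For a volume preserving $C^1$ diffeomorphism $F$, the operator $T_F^*R_{X,Y}T_F$ has the same form as $R_{X,Y}$, with $X$, $Y$ and the metric replaced by their pullbacks. These coefficients depend continuously, in the uniform norm, on $F\in C^1$. By the Lax--Milgram lemma, the operator depends continuously on $F$ in the operator norm on $L^2$. Thus \eqref{e:comm} holds throughout a $C^1$ neighborhood, with $2$ replaced by $1$.

Finally, for $|z|=1$ and any unitary $T$,
\[
|\ip{\mathcal A_iT\Psi,T\Psi}-\ip{\mathcal A_i\Psi,\Psi}|\le2\norm{\mathcal A_i}\,\norm\Psi\,\norm{T\Psi-z\Psi}.
\]
Combining these inequalities proves \eqref{e:compact}.
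\end{proof}

\section{Ergodicity of the two point motion (Lemma \ref{l:erg})}\label{s:erg}

We show that an invariant set which survives all small perturbations cannot move at all, and so must be trivial.

\begin{proof}[Proof of Lemma \ref{l:erg}]
By Lemma \ref{l:scatter}, any nonempty open set of maps $g$ contains a nonempty open subset $\mathscr N$ on which $(f,g)$ is scattering. Let $I(g)\subset L^2(M^2)$ be the space of functions invariant under $U_f$ and $U_g$. By \eqref{e:compact}, it is finite dimensional. Choose $g\in\mathscr N$ that minimizes $\dim I(g)$, and let $E\subset M^2$ be a set with $1_E\in I(g)$. It suffices to show that $E$ has volume $0$ or $1$.

\smallskip\noindent\emph{Step 1: The set $E$ persists.}
Let $g_j\to g$, and let $\Psi_j\in I(g_j)$ be unit vectors with $\Psi_j\rightharpoonup\Psi$. Then $\Psi\in I(g)$. Applying \eqref{e:compact} for $(f,g_j)$ to $\Psi_j-\Psi$ shows that the convergence is strong. Since $\dim I(g_j)\ge\dim I(g)$, orthonormal families in $I(g_j)$ converge, along a subsequence, to a basis of $I(g)$. Hence $1_E$ is a limit of real functions in $I(g_j)$. Their superlevel sets at height $1/2$ are sets $E_j$, invariant for $(f,g_j)$, with $|E\triangle E_j|\to0$.

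\smallskip\noindent\emph{Step 2: The set $E$ does not move.}
By Sobolev embedding, $\norm{1_Z}_{H^{-1/2}}=o(|Z|^{1/2})$ as $|Z|\to0$. So \eqref{e:compact} provides $C_3$ such that every $f\times f$-invariant set $Z$ of sufficiently small volume satisfies
\begin{equation}\label{e:expand}
|Z|\le C_3\,|Z\triangle(g\times g)^{-1}Z|.
\end{equation}
Fix an integer $N>4C_3$, and let $P$ be the finite set of periodic points of $f$ with period at most $N$. Any point outside $P$ lies in arbitrarily small balls $B$ for which $B,fB,\dots,f^{N-1}B$ are disjoint.

Let $h_j\to\id$ be supported in such a ball, and apply Step 1 to $g_j=gh_j$. The set $Z=E\triangle E_j$ is $f\times f$-invariant. Hence its intersection with $W=(B\times M)\cup(M\times B)$ has volume at most $2|Z|/N$. Moreover,
\[
(g\times g)^{-1}Z=E\triangle(h_j\times h_j)E_j.
\]
This set agrees with $Z$ outside $W$, and has the same volume as $Z$. Therefore $|Z\triangle(g\times g)^{-1}Z|\le4|Z|/N$, and \eqref{e:expand} forces $|Z|=0$ for large $j$ in the subsequence.

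For these $j$, the set $E$ is invariant under both $g\times g$ and $g_j\times g_j$, and thus under $h_j\times h_j$. The sequence $h_j$ was arbitrary. So $E$ is invariant under $h\times h$ for every $h$ that is supported in $B$ and close enough to the identity.

\smallskip\noindent\emph{Step 3: The set $E$ is trivial.}
Let $x\ne y$ be points outside $P$. Choose $B$ around $x$ and away from $y$, and let $h$ be a small translation near $x$ in a chart. We find that $1_E$ does not depend on the first variable near $(x,y)$. By symmetry it does not depend on the second. Thus $1_E$ is locally constant, up to null sets, on $\{(x,y):x\ne y,\ x,y\notin P\}$. This set has full measure, and it is connected because $d\ge2$.
\end{proof}

\section{Stability under diffusion (Lemma \ref{l:diff})}\label{s:diff}

\begin{proof}[Proof of Lemma \ref{l:diff}]
The operator $\mathbb S$ solves the advection diffusion equation on $M^2$ with velocity $(v(x,t),v(y,t))$. Let $\Psi_t$ be the solution with $\Psi_0=\Psi$. Let $\varphi_t$ solve the corresponding transport equation, with final value $\varphi_1=\Psi_1$. The gradient bound in \eqref{e:energy}, used backward for $\varphi$ and forward for $\Psi$, gives
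\[
\norm{\nabla\varphi_t}\le C\norm{\nabla\Psi_1}\le C\norm{\nabla\Psi_t}\qquad(0\le t\le1).
\]
Since $\frac d{dt}\ip{\Psi_t,\varphi_t}=-\kappa\ip{\nabla\Psi_t,\nabla\varphi_t}$, the energy identity yields
\[
\bigl|\norm{\mathbb S\Psi}^2-\ip{U_f\Psi,\mathbb S\Psi}\bigr|\le C\kappa\int_0^1\norm{\nabla\Psi_t}^2\,dt\le C\bigl(\norm\Psi^2-\norm{\mathbb S\Psi}^2\bigr).
\]
The lemma now follows from the identity
\[
\norm{\mathbb S\Psi-U_f\Psi}^2=\norm\Psi^2-\norm{\mathbb S\Psi}^2+2\bigl(\norm{\mathbb S\Psi}^2-\Real\ip{U_f\Psi,\mathbb S\Psi}\bigr).\qedhere
\]
\end{proof}

\end{document}
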